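\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{The}{Theorem}[section]
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Pro}[The]{Proposition}
\newtheorem{Cor}[The]{Corollary}
\theoremstyle{definition}
\newtheorem{Defi}[The]{Definition}
\newtheorem{Not}[The]{Notation}
\newtheorem{Rem}[The]{Remark}
\newtheorem{Exam}[The]{Example}

\newcommand{\C}{\mathbf C}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\y}{\mathbf y}
\newcommand{\e}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}

\title[The lower Petrovsky--Oleinik inequality]{Asymptotic sharpness of the
lower Petrovsky--Oleinik inequality for real surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

One of the oldest questions around Hilbert's 16th problem is whether the
classical restrictions on the topology of real algebraic varieties are
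optimal. Petrovsky and Oleinik \cite{PO} proved in 1949 that the real part of
a non singular real surface $X\subset \C P^3$ of degree $d$ satisfies
\[
2-h^{1,1}(X)\ \leq\ \chi(\R X)\ \leq\ h^{1,1}(X),
\qquad h^{1,1}(X)=\tfrac23d^3-2d^2+\tfrac73d .
\]
Our subject is the lower inequality: how negative can the Euler characteristic
of a real surface of large degree be?

For plane curves, Petrovsky \cite{Pet} accompanied his inequalities with
extremal examples. Arnold \cite{Arn} interpreted the general inequalities as
bounds on the index of a gradient vector field, and Khovanskii \cite{Kho}
showed that these bounds are sharp for arbitrary polynomial vector fields. This
does not decide the case of gradients, which is the one that corresponds to
hypersurfaces.

For surfaces the lower bound is attained when $d\leq4$ (see \cite{DK}), but in
high degree the known constructions stay far from it. Primitive combinatorial
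patchworking always gives $\chi(\R X)=-\frac13d^3+\frac43d$, by a theorem of
Itenberg \cite{Ite}. A sum of three Chebyshev polynomials gives
$-\frac12d^3+O(d^2)$ (see Example \ref{cheb}). The surfaces of Bihan \cite{Bih}
and Brugall\'e \cite{Bru} have $b_1(\R X)\sim\frac34d^3$, which together with
the Smith inequality leads to the same constant $-\frac12$. As far as we know,
no better constant has been obtained. Asymptotic sharpness is known for double
planes \cite{Bru} and for surfaces of tridegree $(2k,2l,2)$ in $(\C P^1)^3$
\cite{Ren}; in both cases the problem is one about curves.

We prove that the lower inequality is asymptotically sharp: there are non
singular real surfaces $X_d\subset\C P^3$ of degree $d$ with
\[
\chi(\R X_d)=-\tfrac23d^3+O(d^2).
\]
The analogous statement holds in every non singular projective toric threefold
(Theorem \ref{main} and Corollary \ref{p3}). With an error $o(d^3)$ it holds in
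every non singular real projective threefold which has a real point, for the
multiples of any ample real line bundle (Theorem \ref{general}).

We compute $\chi(\R X)$ from the $d^3+O(d^2)$ points where $X$ is tangent to a
plane of a pencil. The aim is to make two thirds of these points real saddles
and one third non real. The local models are two pencils of elliptic curves,
with $7$ and $4$ critical points. In each of them exactly two critical points
are extrema, and the values at the saddles lie between the values at the
extrema. A Chebyshev base change then makes the saddles real and the extrema
non real. The pencils are used in the proportion $2:1$, so that the proportion
of saddles is $(5+5+2)/(7+7+4)=2/3$. We place each model near a different plane
of the pencil, and glue them with two parameters $0<t\ll\delta\ll1$, one for
each kind of model.

Several ingredients are borrowed. The weights on monomials are those of Viro's
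method \cite{Vir}, which was applied to critical points by Shustin and Itenberg
\cite{Shu,IS}. Hierarchies of parameters, each acting quasi-homogeneously at
its own center, are used for plane branches by Gonz\'alez P\'erez and Risler
\cite{GR}. The Chebyshev base change is Chmutov's device for producing nodes
\cite{Chm}. The pencil with $7$ critical points is a perturbation of the
modular family for $\Gamma_1(5)$, see \cite{Bea,Beu}.

We do not decide whether the value $2-h^{1,1}(X)$ is attained exactly in every
degree. Nor do we treat the upper inequality or the individual Betti numbers.

Sections \ref{definitions} and \ref{pencils} contain preliminaries. The local
models are described in Section \ref{models}, the weights in Section
\ref{weights} and the gluing in Section \ref{gluing}. The main theorems are
stated and proved in Section \ref{last}, which ends with two examples.

\section{Basic notations and definitions}\label{definitions}

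Varieties are complex, and a real structure is an anti-holomorphic involution.
We write $\R X$ for its fixed locus, so that $\chi(X)$ and $\chi(\R X)$ are the
Euler characteristics of the complex variety and of its real part. The
Petrovsky--Oleinik inequalities have the following general form, due to
Comessatti and Kharlamov (see \cite{Kha} and \cite{DK}).

\begin{The}\label{comessatti}
Every non singular connected real projective surface $X$ satisfies
$2-h^{1,1}(X)\leq\chi(\R X)\leq h^{1,1}(X)$.
\end{The}

Let $U$ be an open subset of $\C^3$, invariant under conjugation, with
coordinates $(x,y,z)$. A holomorphic function $F$ on $U$ is {\em real} if it
commutes with conjugation. We put $D(F)=F_{yy}F_{zz}-F_{yz}^2$.

\begin{Defi}
A {\em tangency point} of a real function $F$ is a point of $U$ where
\[
F=F_y=F_z=0,\qquad F_x\,D(F)\neq0 .
\]
Its {\em type} is {\em hyperbolic} if the point is real and $D(F)<0$,
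{\em elliptic} if it is real and $D(F)>0$, and {\em imaginary} if it is not
real.
\end{Defi}

Thus the tangency points are the non degenerate critical points of $x$ on the
part of the surface $F=0$ where $dF\ne0$, and the hyperbolic ones are the
saddles of $x$ on its real part. Tangency points and their types are preserved
when $F$ is multiplied by a real function without zeroes. They are also
preserved by the substitutions $(x,y,z)\mapsto(x_0+ax,by,cz)$ with $x_0\in\R$
and $a,b,c\in\R^*$.

\begin{Lem}\label{stable}
Let $F_t$ be real functions converging to $F$, uniformly on compact sets, as
$t\to0$. If $p$ is a tangency point of $F$, then for small $t$ the function
$F_t$ has a tangency point $p_t$ of the same type, and $p_t\to p$.
\end{Lem}

\begin{proof}
The Jacobian of the map $(F,F_y,F_z)$ at $p$ equals $F_xD(F)\neq0$. Hence, for
small $t$, the corresponding map for $F_t$ has exactly one zero $p_t$ in a
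small ball around $p$, and $p_t\to p$. If $p$ is real then $p_t$ is real by
uniqueness. The remaining conditions are open.
\end{proof}

\section{A reminder on real Lefschetz pencils}\label{pencils}

Let $Z$ be a non singular connected real projective threefold. Let $L$ and $H$
be real line bundles on $Z$, with $L$ ample and $H$ very ample.

\begin{Defi}
An {\em adapted chart} is an open set $U\subset Z$, invariant under
conjugation, together with a real trivialization of $L$ over $U$ and real
holomorphic coordinates $(x,y,z)$ such that $x=\sigma_1/\sigma_0$. Here
$\sigma_0,\sigma_1$ are real sections of $H$, and $\sigma_0$ has no zero in $U$.
\end{Defi}

In an adapted chart a real section of $L^{d}$ is a real function of $(x,y,z)$,
so we may speak of its tangency points.

\begin{Pro}\label{count}
There is a constant $c$, depending only on $Z$, $L$ and $H$, such that the
following holds for all large $d$.
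\begin{enumerate}
\item[(i)] Every non singular $X\in|dL|$ satisfies
$\left|h^{1,1}(X)-\frac23L^3d^3\right|\leq cd^2$.
\item[(ii)] If a real section of $L^d$ has at least $A$ hyperbolic and at least
$I$ imaginary tangency points in an adapted chart, then there is a non singular
real surface $X\in|dL|$ with
\[
|\chi(\R X)+A|\ \leq\ L^3d^3-A-I+cd^2 .
\]
\end{enumerate}
\end{Pro}

\begin{proof}
By adjunction and Riemann--Roch,
\[
\chi(X)=L^3d^3+O(d^2),\qquad \chi(\mathcal O_X)=\tfrac16L^3d^3+O(d^2).
\]
By the Lefschetz theorem $X$ is connected and $h^{0,1}(X)=h^{0,1}(Z)$. Since
$h^{1,1}(X)=\chi(X)-2\chi(\mathcal O_X)+2h^{0,1}(X)$, we get (i).

For (ii), take $d$ so large that $L^d$ is very ample. By Bertini's theorem and
Lemma \ref{stable}, a small real perturbation of the section defines a non
singular surface $X$ and keeps the $A+I$ given points with their types. The
pairs of sections of $H$ which cut a Lefschetz pencil on $X$ form a non empty
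Zariski open set (see \cite{Voi}, Chapter 2). So there is such a real pair
arbitrarily close to $(\sigma_0,\sigma_1)$. Non degenerate critical points
persist, hence this pencil has at least $A$ real saddles and $I$ non real
critical points.

Let $\widetilde X$ be the blow-up of $X$ at the $b=dL\cdot H^2$ base points,
let $C$ be a non singular member of the pencil, and let $\nu$ be the number of
critical points of $\widetilde X\to\C P^1$. We have
$\chi(X)+b=2\chi(C)+\nu$ and $\chi(C)=O(d^2)$, so that $\nu=L^3d^3+O(d^2)$.

The map $\R\widetilde X\to\R P^1$ is a circle valued Morse function. Therefore
$\chi(\R\widetilde X)$ is the number of its extrema minus the number of its
saddles. The given points contribute $-A$, and each of the other $\nu-A-I$
critical points contributes $-1$, $0$ or $1$. Finally,
$\chi(\R X)-\chi(\R\widetilde X)$ is the number of real base points. Hence
\begin{equation}\label{precise}
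|\chi(\R X)+A|\ \leq\ \nu-A-I+b ,
\end{equation}
which implies (ii).
\end{proof}

\section{The local models}\label{models}

\begin{Not}
For $u=(u_1,u_2)\in\Z^2$ we write $\y^u=y^{u_1}z^{u_2}$ and
$\|u\|=\max(|u_1|,|u_2|)$. We consider the Laurent polynomials
\[
G_0=y+\frac1y+z+\frac1z,\qquad
G_1=\frac{(1+y)(1+z)\left(\frac{10}9+y+z\right)}{yz},
\]
and $G_{-1}(y,z)=G_1(1/y,1/z)$. We also put
\[
B_0=\{\pm(1,0),\pm(0,1)\},\quad
B_1=B_0\cup\{\pm(1,-1),(-1,-1)\},\quad B_{-1}=-B_1 .
\]
For $\e\in\{-1,0,1\}$ we then have an expansion with real coefficients
\[
G_\e=g_{\e,0}+\sum_{m\in B_\e}g_{\e,m}\,\y^m,\qquad\text{where } g_{0,0}=0.
\]
Finally, we set $s_0=2$ and $s_1=s_{-1}=5$.
\end{Not}

\begin{Lem}\label{critical}
The function $G_\e$ has exactly $s_\e+2$ critical points in $(\C^*)^2$. They
are real and non degenerate, and the critical values are less than $12$.
Exactly $s_\e$ of them are saddles, and their values lie in the open interval
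$(-\frac1{20},1)$. The values at the other two lie outside $[-\frac1{20},1]$.
\end{Lem}

\begin{proof}
The function $G_0$ has two saddles $\pm(1,-1)$, with value $0$, and two extrema
$\pm(1,1)$, with values $\pm4$. It remains to treat $G_1$.

Put $\ell=\frac{10}9+y+z$. The critical points with $G_1=0$ are the pairwise
intersections $(-1,-1)$, $(-1,-\frac19)$ and $(-\frac19,-1)$ of three real
lines. They are non degenerate saddles.

Where $G_1\neq0$ we have $\partial_y\log G_1=1/\ell-1/(y+y^2)$, and similarly
for $z$. So the other critical points are given by
\[
\ell=y(1+y)=z(1+z),
\]
which forces $y=z$ or $y+z=-1$. At such a point the Hessian matrix of
$\log G_1$ is
\[
\frac1{\ell^2}\begin{pmatrix}2y&-1\\-1&2z\end{pmatrix}.
\]
If $y=z$ then $y^2-y-\frac{10}9=0$, so $y=\frac53$ or $y=-\frac23$. In both
cases $4yz-1>0$, and the point is an extremum. The value of $G_1$ is
$(1+y)^3/y$, that is, $\frac{512}{45}$ or $-\frac1{18}$.

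If $y+z=-1$ then $\ell=\frac19$ and $yz=-\frac19$. This gives two real points,
which are saddles since $4yz-1<0$. There $(1+y)(1+z)=yz$, so the value of $G_1$
is $\frac19$.
\end{proof}

Let $T_n$ be the Chebyshev polynomial, $T_n(\cos\theta)=\cos n\theta$. For
$n\geq1$ we put
\[
P_n=\frac{19+21\,T_n}{40},\qquad Q_n=x^n+12 .
\]

\begin{Lem}\label{model}
In $\C\times(\C^*)^2$:
\begin{enumerate}
\item[(i)] the function $G_\e(y,z)-P_n(x)$ has $s_\e n$ hyperbolic and at least
$2n-4$ imaginary tangency points;
\item[(ii)] the function $G_\e(y,z)-Q_n(x)$ has at least $(s_\e+2)(n-1)$
imaginary tangency points.
\end{enumerate}
\end{Lem}

\begin{proof}
The tangency points of $G_\e(y,z)-R(x)$ are the pairs $(x_0,p)$, where $p$ is a
critical point of $G_\e$ and $x_0$ is a simple root of $R-G_\e(p)$.

If $\gamma\in(-\frac1{20},1)$ then $P_n-\gamma$ has $n$ simple real roots. If
$\gamma$ is real and lies outside $[-\frac1{20},1]$, then $P_n-\gamma$ has $n$
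simple roots, at most two of them real. If $\gamma<12$ then $Q_n-\gamma$ has
$n$ simple roots, at most one of them real. We conclude by Lemma
\ref{critical}.
\end{proof}

\section{A weight function on the lattice}\label{weights}

\begin{Not}
The {\em class} of $u\in\Z^2$ is the element $\e(u)\in\{-1,0,1\}$ which is
congruent to $u_1+u_2$ modulo $3$. We put $\theta(u)=1$ if $\e(u)=0$ and
$\theta(u)=0$ otherwise, and
\[
q(u)=2u_1^2+u_1u_2+2u_2^2,\qquad w(u)=q(u)+2\theta(u).
\]
\end{Not}

The next Lemma shows that the single function $w$ is adapted to the support of
$G_{\e(v)}$ around every lattice point $v$.

\begin{Lem}\label{weight}
Let $v\in\Z^2$ be of class $\e$. There is a function $w_v\colon\Z^2\to\Z$ such
that $m\mapsto w(v+m)-w_v(m)$ is affine, and
\begin{enumerate}
\item[(i)] $w_v(0)=0$ if $\e=0$, and $w_v(0)=-3$ if $\e=\pm1$;
\item[(ii)] $w_v(m)=0$ for $m\in B_\e$;
\item[(iii)] $w_v(m)>0$ for $m\notin B_\e\cup\{0\}$.
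\end{enumerate}
\end{Lem}

\begin{proof}
Put
\[
w_v(m)=q(m)+2\theta(v+m)+\e(m_1+m_2)-2-\e^2 ,
\]
where the third term is the product of $\e$ and $m_1+m_2$. Since
$q(v+m)-q(m)$ is affine in $m$, so is $w(v+m)-w_v(m)$. The case $\e=-1$ follows
from the case $\e=1$ by changing $m$ to $-m$. For $\|m\|\leq1$ the values are
the following.
\[
\begin{array}{|c|c|c|c|}
\hline
m & q(m) & w_v(m),\ \e=0 & w_v(m),\ \e=1\\
\hline
(0,0) & 0 & 0 & -3\\
(1,0),\ (0,1) & 2 & 0 & 0\\
(-1,0),\ (0,-1) & 2 & 0 & 0\\
\pm(1,-1) & 3 & 3 & 0\\
(-1,-1) & 5 & 3 & 0\\
(1,1) & 5 & 3 & 6\\
\hline
\end{array}
\]
We have $q(m)=\frac{15}8m_1^2+2(m_2+\frac14m_1)^2$, and $q$ is symmetric, so
$q(m)\geq\frac{15}8\|m\|^2$. Hence for $k=\|m\|\geq2$ we get
$w_v(m)\geq\frac{15}8k^2-2k-3>0$.
\end{proof}

\section{Gluing the local models}\label{gluing}

\begin{Not}\label{columns}
Let $\Delta\subset\R^3_{\geq0}$ be a convex polytope, not necessarily integral.
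The lattice point $(i,u)\in\Z\times\Z^2$ corresponds to the monomial $x^i\y^u$.
\begin{enumerate}
\item[(i)] The {\em column} of $u\in\Z^2$ is the set
$\{i\in\Z\mid(i,u)\in\Delta\}$. It consists of $k_u\geq0$ consecutive integers,
the least of which is denoted by $i_u$ when $k_u>0$.
\item[(ii)] A point $v\in\Z^2$ is {\em inner} if $k_u\geq10$ whenever
$\|u-v\|\leq1$. We denote by $V$ the finite set of inner points, and we put
$n_v=k_v-9\geq1$ for $v\in V$.
\end{enumerate}
\end{Not}

\begin{The}\label{glue}
For each $v\in V$ let $R_v\in\R[x]$ have degree $n_v$, and put
$M_v=G_{\e(v)}(y,z)-R_v(x)$. There is a real polynomial $F$, with exponents in
$\Delta$, which has at least as many tangency points of each type in $(\C^*)^3$
as all the $M_v$ together have in $\C\times(\C^*)^2$.
\end{The}

\begin{proof}
We define a family $F$ depending on two positive parameters $t$ and $\delta$.
Then we choose $\delta$, and finally $t$.

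\smallskip
{\em The coefficients.} Fix distinct positive numbers $x_v$, for $v\in V$, and
disjoint open discs $\mathcal D_v\subset\C^*$ centered at them. For $u\in\Z^2$
put
\[
N(u)=\{v\in V\mid u-v\in B_{\e(v)}\},\qquad
g(u,v)=g_{\e(v),\,u-v}\quad\text{for }v\in N(u).
\]
The set $N(u)$ has at most $8$ elements and does not contain $u$. If $u\in V$
or $N(u)\neq\emptyset$ then $k_u\geq10$, and we denote by $E_u$ the real span
of $x^{i_u},\dots,x^{i_u+8}$. By Lagrange interpolation, an element of $E_u$
can be given arbitrary real values at any $9$ positive points. We define
$a_u\in\R[x]$ as follows.

\begin{enumerate}
\item[(a)] If $u\notin V$, we choose $a_u\in E_u$ with $a_u(x_v)=g(u,v)$ for
$v\in N(u)$. We take $a_u=0$ if $N(u)$ is empty.

\item[(b)] If $u\in V$ and $\e(u)=0$, we choose $r_u,\tilde r_u\in E_u$ with
$r_u(x_u)=1$, $\tilde r_u(x_u)=0$, and $r_u(x_v)=0$, $\tilde r_u(x_v)=g(u,v)$
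for $v\in N(u)$. We put
\[
a_u=-R_u\Big(\frac{x-x_u}{\delta}\Big)\,r_u(x)+\tilde r_u(x).
\]

\item[(c)] If $u\in V$ and $\e(u)=\pm1$, let $\kappa_u$ be the leading
coefficient of $R_u$. We choose $r_u\in E_u$ with $r_u(x_u)=1$ and
$-\kappa_u(x_v-x_u)^{n_u}r_u(x_v)=g(u,v)$ for $v\in N(u)$. We put
\[
a_u=t^3\left(g_{\e(u),0}-R_u\Big(\frac{x-x_u}{t^{3/n_u}}\Big)\right)r_u(x).
\]
\end{enumerate}
The elements of $E_u$ chosen here do not depend on $t$ or $\delta$. All
exponents of $a_u$ lie in the column of $u$, because $8+n_u=k_u-1$ for
$u\in V$. Hence
\[
F=\sum_u t^{w(u)}a_u(x)\,\y^u
\]
is a real polynomial with exponents in $\Delta$.

For fixed $\delta$, each $a_u$ has a limit $a_u^0$ as $t\to0$. It is $a_u$
itself in cases (a) and (b), and it is $-\kappa_u(x-x_u)^{n_u}r_u(x)$ in case
(c). By construction,
\begin{equation}\label{values}
a^0_{v+m}(x_v)=g_{\e(v),m}\qquad\text{for } v\in V,\ m\in B_{\e(v)}.
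\end{equation}
Moreover, $a_u^0$ does not depend on $\delta$ when $\e(u)\neq0$.

For $v\in V$, write $w(v+m)=w_v(m)+\alpha m_1+\beta m_2+\gamma$, using Lemma
\ref{weight}. Multiplying $F$ by $t^{-\gamma}\y^{-v}$ and then substituting
$(t^{-\alpha}y,t^{-\beta}z)$ for $(y,z)$, we obtain
\[
F^v=\sum_m t^{w_v(m)}a_{v+m}(x)\,\y^m .
\]
So $F$ and $F^v$ have the same number of tangency points of each type in
$\mathcal D_v\times(\C^*)^2$. The discs are disjoint. It is therefore enough to
show that, for each $v\in V$ and each type, $F^v$ has at least as many tangency
points in $\mathcal D_v\times(\C^*)^2$ as $M_v$ has in $\C\times(\C^*)^2$. Note
that $M_v$ has finitely many of them.

\smallskip
{\em The choice of $\delta$.} Let $v\in V$ be of class $0$. By Lemma
\ref{weight}, as $t\to0$ with $\delta$ fixed, $F^v$ converges to
\[
\Phi^v_\delta=-R_v\Big(\frac{x-x_v}{\delta}\Big)r_v(x)+\tilde r_v(x)
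+\sum_{m\in B_0}a^0_{v+m}(x)\,\y^m .
\]
The four points $v+m$ have class $\pm1$, so the last sum does not depend on
$\delta$. By (\ref{values}) and the conditions in (b),
\[
\lim_{\delta\to0}\Phi^v_\delta(x_v+\delta x,y,z)=-R_v(x)+G_0(y,z)=M_v .
\]
By Lemma \ref{stable} we can fix $\delta$ so small that, for all $v\in V$ of
class $0$, the tangency points of $M_v$ give distinct tangency points of
$\Phi^v_\delta$ of the same types, with $x\in\mathcal D_v$.

\smallskip
{\em The choice of $t$.} Now $\delta$ is fixed. For $v$ of class $0$, the
points just found persist in $F^v$ for small $t$, again by Lemma \ref{stable}.

Let $v\in V$ be of class $\e=\pm1$ and put $\tau=t^{3/n_v}$. We examine the
coefficient of $\y^m$ in $F^v(x_v+\tau x,y,z)$ as $t\to0$.
\begin{itemize}
\item For $m=0$ we have $w_v(0)=-3$. The coefficient is
$(g_{\e,0}-R_v(x))\,r_v(x_v+\tau x)$, and it tends to $g_{\e,0}-R_v(x)$.
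\item For $m\in B_\e$ we have $w_v(m)=0$. The coefficient is
$a_{v+m}(x_v+\tau x)$, and it tends to $a^0_{v+m}(x_v)=g_{\e,m}$.
\item For any other $m$ we have $w_v(m)>0$, while $a_{v+m}$ has a finite limit.
The coefficient tends to $0$.
\end{itemize}
Thus $F^v(x_v+\tau x,y,z)$ converges to $M_v$. By Lemma \ref{stable}, for small
$t$ the tangency points of $M_v$ give distinct tangency points of $F^v$ of the
same types, with $x\in\mathcal D_v$. Since $V$ is finite, one value of $t$
works for all $v$.
\end{proof}

\begin{Pro}\label{dilate}
Let $K\subset\R^3_{\geq0}$ be a three dimensional convex polytope and let
$\lambda\in[0,1]$. There are real polynomials $F_d$, with exponents in $dK$,
having in $(\C^*)^3$ at least $A_d$ hyperbolic and $I_d$ imaginary tangency
points, where
\[
A_d=4\lambda\vol(K)d^3+O(d^2),\qquad I_d=(6-4\lambda)\vol(K)d^3+O(d^2).
\]
\end{Pro}

\begin{proof}
Choose $c$ such that $K'=\{(i,u)\in K\mid u_1\leq c\}$ has volume
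$\lambda\vol(K)$. We apply Theorem \ref{glue} to $\Delta=dK$, with
$R_v=P_{n_v}$ if $v_1\leq cd$ and $R_v=Q_{n_v}$ otherwise.

The lattice points $(i,u)$ with $\e(u)=\e$ form a coset of a sublattice of
index $3$. So $dK$ contains $\frac13\vol(K)d^3+O(d^2)$ of them, and $dK'$
contains $\frac\lambda3\vol(K)d^3+O(d^2)$. If a lattice point $(i,u)\in dK$ is
at distance at least $6$ from the boundary of $dK$, then $u$ is inner. Hence
only $O(d^2)$ lattice points of $dK$ lie over points which are not inner. Also
$\#V=O(d^2)$. It follows that, for each $\e$,
\begin{align*}
\sum_{v\in V,\ \e(v)=\e,\ v_1\leq cd}n_v&=\tfrac\lambda3\vol(K)d^3+O(d^2),\\
\sum_{v\in V,\ \e(v)=\e,\ v_1> cd}n_v&=\tfrac{1-\lambda}3\vol(K)d^3+O(d^2).
\end{align*}
Now use Lemma \ref{model} and $s_{-1}+s_0+s_1=12$. Up to $O(d^2)$, the first
group of models contributes $4\lambda\vol(K)d^3$ hyperbolic and
$2\lambda\vol(K)d^3$ imaginary points. The second group contributes
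$6(1-\lambda)\vol(K)d^3$ imaginary points.
\end{proof}

\section{Surfaces with asymptotically minimal Euler characteristic}\label{last}

\subsection{Surfaces in projective space and in toric threefolds}

\begin{The}\label{main}
Let $Z$ be a non singular projective toric threefold with its standard real
structure, let $L$ be an ample line bundle on $Z$, and let $\lambda\in[0,1]$.
There are non singular real surfaces $X_d\in|dL|$ such that
\[
\chi(\R X_d)=-\tfrac23\lambda\,L^3d^3+O(d^2).
\]
For $\lambda=1$ they satisfy $\chi(\R X_d)=2-h^{1,1}(X_d)+O(d^2)$.
\end{The}

\begin{proof}
Let $K$ be the polytope of $L$, so that $L^3=6\vol(K)$. Since $Z$ is non
singular, $L$ is very ample, and we may assume that the origin is a vertex of
$K$ whose edges lie on the positive coordinate half-axes. Then
$K\subset\R^3_{\geq0}$, and the monomials $1$ and $x$ are sections of $L$. So
the torus $(\C^*)^3$ is an adapted chart, with $H=L$.

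The polynomial $F_d$ of Proposition \ref{dilate} is a real section of $L^d$,
and $A_d+I_d=L^3d^3+O(d^2)$. Proposition \ref{count} (ii) gives a surface with
$\chi(\R X_d)=-A_d+O(d^2)$, which is the first assertion. The second follows
from Proposition \ref{count} (i).
\end{proof}

\begin{Cor}\label{p3}
The minimum of $\chi(\R X)$ over the non singular real surfaces
$X\subset\C P^3$ of degree $d$ is $-\frac23d^3+O(d^2)$.
\end{Cor}

\begin{proof}
Combine Theorem \ref{main}, for $L=\mathcal O(1)$ and $\lambda=1$, with Theorem
\ref{comessatti}.
\end{proof}

\begin{Rem}
For $X\subset\C P^3$, let $h_+$ be the dimension of the space of real
$(1,1)$-classes fixed by the real structure. The Lefschetz fixed point formula
reads $\chi(\R X)=2-h^{1,1}(X)+2h_+$. So on the surfaces obtained with
$\lambda=1$ the real structure acts as $-1$ on a subspace of codimension
$O(d^2)$ in $H^{1,1}(X)$.
\end{Rem}

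\subsection{Surfaces in an arbitrary real threefold}

Let $L$ be an ample line bundle on a non singular connected projective
threefold $Z$. Fix a point $p$, rational functions $(x,y,z)$ which are local
coordinates centered at $p$, and a trivialization of $L$ near $p$. To a non
zero section of $L^d$ we associate the lexicographically smallest exponent of
its Taylor series. Let $\Gamma_d\subset\Z^3_{\geq0}$ be the set of these
exponents. The {\em Newton--Okounkov body} $\Omega$ is the closed convex hull
of $\bigcup_{d\geq1}\frac1d\Gamma_d$. We use the following two facts (see
\cite{LM}, Lemma 2.2 and Theorem 2.3, and \cite{KK}, Theorem 1.6).

\begin{The}\label{okounkov}
The set $\Omega$ is compact, of volume $L^3/6$. If $K$ is a polytope contained
in the interior of $\Omega$, then $dK\cap\Z^3\subset\Gamma_d$ for all large $d$.
\end{The}

\begin{The}\label{general}
Let $Z$ be a non singular connected real projective threefold with
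$\R Z\neq\emptyset$, and let $L$ be an ample real line bundle on $Z$. For large
$d$ there are non singular real surfaces $X_d\in|dL|$ with
\[
\chi(\R X_d)=2-h^{1,1}(X_d)+o(d^3)=-\tfrac23L^3d^3+o(d^3).
\]
\end{The}

\begin{proof}
Take $p\in\R Z$ and a very ample power $H$ of $L$. There are real sections
$\sigma_0,\dots,\sigma_3$ of $H$ such that $\sigma_0(p)\neq0$ and the quotients
$\sigma_1/\sigma_0$, $\sigma_2/\sigma_0$, $\sigma_3/\sigma_0$ are local
coordinates $(x,y,z)$ centered at $p$. With a real trivialization of $L$ they
define an adapted chart $U$.

Let $K$ be a three dimensional convex polytope in the interior of $\Omega$. Fix
a large $d$, and let $F_d$ be given by Proposition \ref{dilate} with
$\lambda=1$. Denote its coefficients by $c_\alpha$, for $\alpha\in dK\cap\Z^3$.
By Theorem \ref{okounkov}, for each such $\alpha$ there is a section $f_\alpha$
of $L^d$ whose Taylor series is $x^{\alpha_1}y^{\alpha_2}z^{\alpha_3}$ plus
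lexicographically larger terms. Replacing $f_\alpha$ by its real part, we may
assume that it is real.

Let $\omega=(N^2,N,1)$, where the integer $N$ exceeds all coordinates of all
these $\alpha$. Then $\langle\omega,\beta\rangle>\langle\omega,\alpha\rangle$
for every $\beta\in\Z^3_{\geq0}$ lexicographically larger than $\alpha$. For
$\eta>0$ consider the real section
\[
f^\eta=\sum_\alpha c_\alpha\,\eta^{-\langle\omega,\alpha\rangle}f_\alpha .
\]
As $\eta\to0$, the function $f^\eta(\eta^{N^2}x,\eta^Ny,\eta z)$ converges to
$F_d$, uniformly on compact subsets of $\C^3$. By Lemma \ref{stable}, for small
$\eta$ the section $f^\eta$ has at least $A_d$ hyperbolic and $I_d$ imaginary
tangency points in $U$.

Let $\mu_d$ be the minimum of $\chi(\R X)$ over the non singular real
$X\in|dL|$. Proposition \ref{count} (ii) gives
\[
\limsup_{d\to\infty}\ \mu_d/d^3\ \leq\ L^3-10\vol(K).
\]
As $K$ exhausts $\Omega$, the right hand side tends to $-\frac23L^3$. On the
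other hand $\liminf\mu_d/d^3\geq-\frac23L^3$, by Theorem \ref{comessatti} and
Proposition \ref{count} (i).
\end{proof}

\subsection{Examples}

\begin{Exam}\label{cheb}
Consider $F=T_d(x)+T_d(y)+T_d(z)$. The function $T_d(y)+T_d(z)$ has
$\frac12d^2+O(d)$ saddles, with value $0$, and $\frac12d^2+O(d)$ extrema, with
values $\pm2$. As in Lemma \ref{model}, $F$ has $\frac12d^3+O(d^2)$ hyperbolic
and $\frac12d^3+O(d^2)$ imaginary tangency points. The resulting surface has
$\chi(\R X)=-\frac12d^3+O(d^2)$. Here only one half of the critical points of
the pencil are saddles, against $\frac57$ for $G_1$.
\end{Exam}

\begin{Exam}
We make the construction explicit for $Z=\C P^3$, taking $R_v=P_{n_v}$ for all
$v$. The inner points are the $v$ with $v_1,v_2\geq1$ and $j=v_1+v_2\leq d-11$.
There are $j-1$ of them for each $j$, and $n_v=d-8-j$. In (\ref{precise}) we
have $\nu=d(d-1)^2$ and $b=d$. We obtain a non singular real surface of degree
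$d$ with
\[
\chi(\R X)\ \leq\ d(d-1)^2+d-\sum_{j=2}^{d-11}(j-1)\big(e_j\,(d-8-j)-4\big),
\]
where $e_j=6$ if $3$ divides $j$, and $e_j=12$ otherwise. The mean value of
$e_j$ is $10$, so the sum is $\frac53d^3+O(d^2)$.
\end{Exam}

\end{document}
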